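\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\cd}{cd}
\newcommand{\Z}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}

\title{Hyperbolic extensions of free groups by surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{free group, automorphism, hyperbolic extension, surface group}
\subjclass[2020]{20F67, 20E36, 20F65}

\begin{document}

\begin{abstract}
By means of an explicit family of finite graphs it is shown that the
fundamental group of any closed hyperbolic surface acts on a non-abelian
free group of finite rank with word-hyperbolic semidirect product. The
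same holds for all graph products of finite groups over a pentagon. It
follows that some group of the form $F_n\rtimes F_m$ embeds into a
hyperbolic group without being hyperbolic itself.
\end{abstract}

\maketitle

\section{Introduction}

Consider an exact sequence
$$1\longrightarrow F_n\longrightarrow G\longrightarrow Q\longrightarrow 1,$$
where $F_n$ is free of finite rank $n\geq 2$ and $G$ is word-hyperbolic.
Then $Q$ is hyperbolic too (Mosher \cite{Mo}), and the induced map
$Q\to\Out(F_n)$ has finite kernel. For $Q=\Z$ such sequences correspond
to the automorphisms without non-trivial periodic conjugacy classes
(Bestvina and Feighn \cite{BF1}, Brinkmann \cite{Bri}). Larger quotients
have been obtained by various ping-pong arguments (see Bestvina, Feighn
and Handel \cite{BFH}, Kapovich and Lustig \cite{KL}, Dowdall and Taylor
\cite{DT}, Uyanik \cite{Uy}), and there is by now a substantial general
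theory of such extensions, see for instance \cite{MS,DT,BHLM}. In all
examples known to us, however, the group $Q$ is virtually free. If the
kernel is only required to be finitely generated, then by Rips \cite{Ri}
every finitely presented group occurs as quotient.

One is thus led to ask whether $Q$ can be one-ended, and in the first
place whether it can be the fundamental group of a closed surface. This
is the counterpart for free groups of the well known question about
hyperbolic surface-by-surface groups, see Farb and Mosher \cite{FM}.
Towards the latter, Kent and Leininger \cite{KeL} have constructed purely
pseudo-Anosov surface subgroups of mapping class groups. These do not
give examples here, since the mapping classes of a punctured surface
permute the finitely many peripheral conjugacy classes.

In this paper the question for free groups is answered affirmatively.
For $s\in\Z/5$ let $A_s$ be a non-trivial finite group, and set
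\begin{align*}
P&=\langle A_0,\dots,A_4\mid [A_s,A_{s+2}]=1\ \text{ for all } s\in\Z/5\rangle,\\
K&=\ker\,(P\to A_0\times\dots\times A_4).
\end{align*}
If all $A_s$ have order $2$, then $P$ is the reflection group of a
right-angled hyperbolic pentagon, and $K$ is a closed surface group. Let
$q=\max|A_s|$, choose a prime $p>(15q)^{5q}$, and put
$$\lambda(s,i)=(15q)^{qs+i-1}\qquad(0\leq s\leq 4,\ 1\leq i\leq q).$$
To any $a=(a_s)\in\{1,\dots,q\}^{\Z/5}$ we associate a graph $\Gamma(a)$.
Its vertex set is the disjoint union of five copies $V_s$ of $\Z/p$, with
base point $\ast=0\in V_0$. It has an edge $(s,x,\varepsilon)$ of
\emph{colour} $s$ for any $s\in\Z/5$ and any
$(x,\varepsilon)\in\Z/p\times\{\pm1\}$ other than $(0,+1)$, attached as
follows:
$$
\begin{array}{lll}
\text{initial vertex:}&\lambda(s,a_s)\,(x-\varepsilon\,a_{s-1})&\in V_s\,,\\[3pt]
\text{terminal vertex:}&\lambda(s,a_s)\,(x+\varepsilon\,a_{s+1})&\in V_{s+1}\,.
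\end{array}
$$

\begin{theorem}\label{main}
For $n=5p-4$ the graphs $\Gamma(a)$ define a homomorphism
$K\to\Aut(F_n)$ such that $F_n\rtimes K$ is hyperbolic. More generally,
if a group $Q$ has a subgroup of finite index which is isomorphic to a
quasiconvex subgroup of $P$, then there is a hyperbolic semidirect
product $F_N\rtimes Q$ with $2\leq N<\infty$. This applies to the
fundamental group of every closed surface of negative Euler
characteristic.
\end{theorem}

The freedom in the choice of the $A_s$ has a consequence for subgroups
of hyperbolic groups. Brady \cite{Bra} found a finitely presented such
subgroup which is not hyperbolic; it has no finite classifying space.
Italiano, Martelli and Migliorini \cite{IMM} found one with a finite
classifying space, of dimension $4$ in an ambient group of dimension $5$.
They thereby showed that a group with finite classifying space and
without Baumslag--Solitar subgroups need not be hyperbolic. To our
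knowledge no example of dimension $2$ was known.

\begin{theorem}\label{second}
There is a hyperbolic group of the form $(F_n\rtimes F_m)\rtimes\Z$ in
which the subgroup $F_n\rtimes F_m$ is not hyperbolic. In particular,
there is a finite aspherical $2$--complex whose fundamental group is not
hyperbolic and contains no Baumslag--Solitar group.
\end{theorem}

Both dimensions are the least possible, since finitely presented
subgroups of hyperbolic groups of cohomological dimension $2$ are
hyperbolic (Gersten \cite{Ge}).

Our approach has some resemblance to that of J\"ager and Lustig \cite{JL}. They
write down automorphisms which can be controlled equally well in both
directions of iteration, and they rule out fixed words and invariant
free factors by a finite inspection of the turns at a single vertex and
of a blow-up of this vertex. We inspect turns for a whole group
of automorphisms. Each generator of $P$ replaces one blow-up of a vertex
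by another one, and the property to be inspected is that no turn is
short in both. Theorem \ref{second} and some remaining questions are
treated in Section \ref{end}.

\section{The automorphisms defined by $\Gamma(a)$}\label{aut}

We first recall the geometry of $P$, see Bourdon \cite{Bo} or
\cite[Chapter II.12]{BH}. There is a CAT$(-1)$ complex $X$, made of
regular right-angled hyperbolic pentagons, on which $P$ acts properly
and cocompactly. Its faces, edges and vertices correspond to the
elements $\gamma\in P$, the cosets $\gamma A_s$ and the cosets
$\gamma(A_s\times A_{s+2})$ respectively. Hence $P$ is hyperbolic, and
its finite index subgroup $K$ acts freely on $X$. We give $P$ the word
metric defined by the non-trivial elements of the $A_s$.

Let $E_s\subset\Gamma(a)$ be the subgraph which consists of
$V_s\cup V_{s+1}$ and of the edges of colour $s$. Put
$d=\lambda(s,a_s)(a_{s-1}+a_{s+1})$, and notice that $d\neq0$ in $\Z/p$.
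If the omitted edge $(s,0,+1)$ were present, then every $z\in V_s$ would
be joined precisely to $z+d$ and $z-d$ in $V_{s+1}$. As $p$ is an odd
prime, this gives a single cycle of length $2p$. Thus
\begin{equation}\label{arc}
E_s\text{ is an arc which passes through all $2p$ vertices of }V_s\cup V_{s+1}.
\end{equation}
In particular $\Gamma(a)$ is connected, and its fundamental group has
rank $5(2p-1)-5p+1=n$.

The coordinate $a_s$ occurs in the definition of $\Gamma(a)$ in three
places: at the edges of colour $s$, at the initial ends of the edges of
colour $s+1$, and at the terminal ends of the edges of colour $s-1$. All
of these lie in $E_s$. Hence the pointed graph $\Gamma(a)/E_s$, obtained
by contracting $E_s$ to a vertex, \emph{does not depend on $a_s$}.
Similarly, the arcs $E_s$ and $E_{s+2}$ are disjoint, and the pointed
graph obtained by contracting each of them depends neither on $a_s$ nor
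on $a_{s+2}$. By \eqref{arc} all these contractions are homotopy
equivalences.

Number the elements of $A_s$ by $1,\dots,|A_s|$. The image of
$\gamma\in P$ in $A_0\times\dots\times A_4$ then defines a vector
$a(\gamma)$, and we write $\Gamma_\gamma=\Gamma(a(\gamma))$. For
$x\in A_s$ we have $\Gamma_\gamma/E_s=\Gamma_{\gamma x}/E_s$. Let
$$h(\gamma,x)\colon\ \pi_1(\Gamma_\gamma,\ast)\longrightarrow
\pi_1(\Gamma_\gamma/E_s,\ast)\longrightarrow\pi_1(\Gamma_{\gamma x},\ast)$$
be the isomorphism given by the first contraction, followed by the
inverse of the second one. (This is the usual way of moving in Outer
space \cite{CV}.) Clearly $h(\gamma,1)$ is the identity, and
$h(\gamma x,x')\,h(\gamma,x)=h(\gamma,xx')$ for $x,x'\in A_s$. For
$x\in A_s$ and $y\in A_{s+2}$ one has
$$h(\gamma x,y)\,h(\gamma,x)=h(\gamma y,x)\,h(\gamma,y).$$
Indeed, the four graphs involved have the same quotient by $E_s$ and
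$E_{s+2}$, and each of the four isomorphisms commutes with the
isomorphisms onto the fundamental group of this quotient.

We have checked all defining relations of $P$. Hence, with
$F_n=\pi_1(\Gamma_1,\ast)$, composition along any word which represents
$\gamma$ gives a well defined isomorphism
$$\Phi_\gamma\colon F_n\to\pi_1(\Gamma_\gamma,\ast).$$
As $h(\gamma,x)$ depends only on $a(\gamma)$ and $x$, we have
$\Phi_k\in\Aut(F_n)$ and $\Phi_{k\gamma}=\Phi_\gamma\Phi_k$ for
$k\in K$. The homomorphism of Theorem \ref{main} is
$$\rho\colon K\to\Aut(F_n),\qquad \rho(k)=\Phi_k^{-1}.$$

\section{The turns of $\Gamma(a)$}\label{turns}

The numbers $\lambda(s,i)$ have been chosen so that the following holds:
\begin{equation}\label{indep}
\text{if }\sum c_{s,i}\,\lambda(s,i)\equiv0 \bmod p
\text{ with integers }|c_{s,i}|\leq14q,\text{ then all }c_{s,i}=0.
\end{equation}
Indeed, the sum has absolute value less than $(15q)^{5q}<p$, so that it
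vanishes as an integer. The non-zero coefficient which belongs to the
lowest power of $15q$ would then be divisible by $15q$.

Fix a colour $s$, and regard the arc $E_s$ as a blow-up of the
corresponding vertex of $\Gamma(a)/E_s$. A \emph{germ} at this vertex is
the initial end of an edge of colour $s+1$ or the terminal end of an
edge of colour $s-1$. If $\ast\in E_s$, then the base point counts as one
further germ. A \emph{turn} is a pair of distinct germs. Its
\emph{length} in $\Gamma(a)$ is the distance in $E_s$ between the
vertices at which the two germs are attached.

\begin{lemma}\label{long}
Assume that $a$ and $a'$ differ precisely in the coordinate $s$. Then
every turn at $E_s$ has length at least $8$ in $\Gamma(a)$ or in
$\Gamma(a')$.
\end{lemma}

\begin{proof}
For a germ $u$ let $z_a(u)\in\Z/p$ be the label of the vertex of
$V_s\cup V_{s+1}$ at which it is attached in $\Gamma(a)$. The definition
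of the graphs gives $z_{a'}(u)-z_a(u)=(a'_s-a_s)\,v(u)$, where
$$
v(u)=\begin{cases}
-\varepsilon\,\lambda(s+1,a_{s+1})&\text{if $u$ is the initial end of }(s+1,x,\varepsilon),\\
\phantom{-}\varepsilon\,\lambda(s-1,a_{s-1})&\text{if $u$ is the terminal end of }(s-1,x,\varepsilon),\\
\phantom{-}0&\text{if $u$ is the base point.}
\end{cases}
$$
Suppose that the turn $(u,u')$ has length at most $7$ in both graphs.
Along an edge of $E_s\subset\Gamma(a)$ the label changes by
$\pm\lambda(s,a_s)(a_{s-1}+a_{s+1})$. Hence there are integers $c,c'$ of
absolute value at most $14q$ with
$$z_a(u')-z_a(u)=c\,\lambda(s,a_s),\qquad
z_{a'}(u')-z_{a'}(u)=c'\,\lambda(s,a'_s).$$
Subtraction gives
$$(a'_s-a_s)\,(v(u')-v(u))\equiv c'\,\lambda(s,a'_s)-c\,\lambda(s,a_s)\mod p.$$
This is a relation between four distinct ones of the numbers
$\lambda(\cdot,\cdot)$, and \eqref{indep} applies to it. We obtain
$v(u)=v(u')$ and $c=0$. By the first equation $u$ and $u'$ are both the
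base point, or else they belong to edges with the same colour and the
same sign $\varepsilon$. By the second one $z_a(u)=z_a(u')$, so that
these edges also have the same $x$. Thus $u=u'$, a contradiction.
\end{proof}

Now fix $g\in F_n$. For $\gamma\in P$ consider the reduced loop at $\ast$
in $\Gamma_\gamma$ which represents $\Phi_\gamma(g)$. Let
$\ell_s(\gamma)$ be the number of times it crosses an edge of colour $s$,
and let
$$L_g(\gamma)=\ell_0(\gamma)+\dots+\ell_4(\gamma)$$
be its length. We claim that for any $\gamma\in P$ and any non-trivial
$x\in A_s$ one has
\begin{align}
\ell_t(\gamma x)&=\ell_t(\gamma)\qquad\text{for }t\neq s,\label{a}\\
\ell_s(\gamma)+\ell_s(\gamma x)&\geq4\,(\ell_{s-1}(\gamma)+\ell_{s+1}(\gamma)),\label{b}\\
\ell_s(\gamma)&\leq2p\,(\ell_{s-1}(\gamma)+\ell_{s+1}(\gamma)).\label{c}
\end{align}

We can assume $g\neq1$. Since $E_s$ is a tree, erasing the edges of
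colour $s$ from the loop in $\Gamma_\gamma$ gives a non-trivial reduced
loop $\omega$ in $\Gamma_\gamma/E_s$. By the definition of $h(\gamma,x)$,
the loop in $\Gamma_{\gamma x}$ gives the same $\omega$. This proves
\eqref{a}.

Every visit of $\omega$ to the contracted vertex defines a turn. If
$\ast\in E_s$, then this includes the visits at the beginning and at the
end of $\omega$, where one of the two germs is the base point. The
numbers $\ell_s(\gamma)$ and $\ell_s(\gamma x)$ are the sums of the
lengths of these turns, in $\Gamma_\gamma$ and in $\Gamma_{\gamma x}$
respectively. An edge of colour $s\pm1$ has precisely one end in $E_s$,
an edge of colour $s\pm2$ has none, and every visit uses one or two edge
ends. Hence the number of visits lies between
$\frac12(\ell_{s-1}(\gamma)+\ell_{s+1}(\gamma))$ and
$\ell_{s-1}(\gamma)+\ell_{s+1}(\gamma)$. Now \eqref{b} follows from
Lemma \ref{long}, and \eqref{c} from \eqref{arc}.

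\section{The growth of loops in $\Gamma(a)$}\label{growth}

We use the following form of the flaring conditions of
\cite{BF1,MS,DT}.

\begin{definition}
Let $Q$ be a hyperbolic group with a word metric $d$. A family of
functions $L\colon Q\to[0,\infty)$ \emph{flares} if there are constants
$C\geq1$ and $\mu>1$ such that every $L$ in the family satisfies:
\begin{enumerate}
\item[(F1)] $L(y)\leq C\,L(x)$ whenever $d(x,y)=1$;
\item[(F2)] $L(y)\leq C\,\bigl(\mu^{-d(x,y)}L(x)+\mu^{-d(y,z)}L(z)\bigr)$
whenever $y$ lies on a geodesic from $x$ to $z$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{flare}
The family of functions $L_g$ on $P$, for $g\in F_n$, flares.
\end{proposition}

\begin{proof}
Fix $g\neq1$ and write $L=L_g$. By \eqref{a} and \eqref{c}, condition
(F1) holds with the constant $2p+1$.

Let $\gamma_0,\dots,\gamma_M$ be a geodesic in $P$. Its \emph{step} $k$,
for $1\leq k\leq M$, has \emph{colour} $s_k$ if
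$\gamma_{k-1}^{-1}\gamma_k\in A_{s_k}$. Two colours are called
\emph{close} if their difference is $0$ or $\pm1$. We need two
observations.

\begin{enumerate}
\item[(i)] Between any two steps of the same colour $s$ there is a step
of colour $s+1$ or $s-1$. Otherwise two letters from $A_s$ could be
commuted next to each other and be merged. In particular, consecutive
steps have distinct colours.
\item[(ii)] If $s\neq s'$, then at most one of the five colours is close
neither to $s$ nor to $s'$.
\end{enumerate}

The \emph{weight} of step $k$ is
$w_k=\max(\ell_{s_k}(\gamma_{k-1}),\ell_{s_k}(\gamma_k))$. From \eqref{a}
and \eqref{b} we get
\begin{equation}\label{weight}
w_k\geq2\,\ell_t(\gamma_{k-1})=2\,\ell_t(\gamma_k)\qquad\text{for }t=s_k\pm1.
\end{equation}
We say that the step is \emph{rising} if $w_k=\ell_{s_k}(\gamma_k)>0$,
and \emph{falling} if $w_k=\ell_{s_k}(\gamma_{k-1})>0$. These two notions
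are exchanged if the geodesic is reversed.

\medskip
\noindent{\bf Claim 1}\quad \emph{Let $j<k$ be steps with close colours.
If $j$ is rising, then $k$ is rising and $w_k\geq2w_j$.}

\smallskip
We use induction on $k-j$. If some step strictly between $j$ and $k$ has
a colour close to both $s_j$ and $s_k$, we apply the induction hypothesis
twice. Otherwise $s_k=s_j\pm1$ by (i), and no step in between has colour
$s_j$ or $s_k$. Then \eqref{a} and \eqref{weight} give
$$w_k\geq2\,\ell_{s_j}(\gamma_{k-1})=2\,\ell_{s_j}(\gamma_j)=2w_j$$
and
$$\ell_{s_k}(\gamma_{k-1})=\ell_{s_k}(\gamma_j)\leq\tfrac12w_j<w_k\,.$$
Hence $k$ is rising.

\medskip
\noindent{\bf Claim 2}\quad \emph{If $j<k\leq M-2$ are rising steps, then}
$$L(\gamma_M)\geq2^{(M-k-1)/10}\min(w_j,w_k).$$

If $s_j=s_k$, we replace $k$ by an intermediate step as in (i). By
Claim 1 it is rising and has weight at least $w_j$, so that the assertion
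only becomes stronger. Thus we can assume $s_j\neq s_k$. By (i) and (ii),
at least $(M-k-1)/2$ of the steps after $k$ have a colour close to $s_j$
or to $s_k$. Hence one such colour $t$ occurs $r\geq(M-k-1)/10>0$ times
after $k$. By Claim 1 these $r$ steps are all rising, and the last of
them has weight at least $2^r\min(w_j,w_k)$. By \eqref{a} this weight is
equal to $\ell_t(\gamma_M)$.

\medskip
\noindent{\bf Claim 3}\quad \emph{For $1\leq k<M$ one has
$L(\gamma_k)\leq(4p+5)\max(w_k,w_{k+1})$.}

\smallskip
Let $w=\max(w_k,w_{k+1})$. If $t$ is close to $s_k$ or to $s_{k+1}$, then
$\ell_t(\gamma_k)\leq w$, by \eqref{weight} and the definition of the
weights. By (i) and (ii) at most one colour $t$ remains, and for it
\eqref{c} gives $\ell_t(\gamma_k)\leq4pw$.

\medskip
We now prove (F2) for $x=\gamma_0$, $y=\gamma_m$ and $z=\gamma_M$, with
$\mu=2^{1/10}$. If $m<5$ or $m>M-5$, it follows from (F1). Otherwise we
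apply Claim 3 for $k=m-2$, $m$ and $m+2$. Together with (F1) this gives
three distinct steps among $m-2,\dots,m+3$ of weight at least
$\delta L(\gamma_m)>0$, where $\delta=(4p+5)^{-1}(2p+1)^{-2}$. Two of
them are rising, or two of them are falling. In the first case Claim 2
gives
$$L(\gamma_M)\geq\delta\,2^{(M-m-4)/10}L(\gamma_m).$$
In the second case the same claim, for the reversed geodesic, gives
$$L(\gamma_0)\geq\delta\,2^{(m-4)/10}L(\gamma_m).$$
Either inequality implies (F2), with a constant that depends only on $p$.
\end{proof}

\begin{remark}
If all $A_s$ have order $2$ and \eqref{b} is replaced by an equality,
then \eqref{a} and \eqref{b} describe a linear reflection representation
of $P$ in the sense of Tits and Vinberg \cite{Vi}. Claim 1 imitates the
familiar growth of root coordinates along a reduced word. For the
expansion properties of such representations compare Danciger,
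Gu\'eritaud and Kassel \cite{DGK}.
\end{remark}

\section{The hyperbolicity of $F_n\rtimes K$}\label{hyp}

Let $Q$ be a hyperbolic group, and let $F$ be a non-abelian free group
with a fixed finite basis and word length $|\cdot|$. We say that a
homomorphism $\sigma\colon Q\to\Aut(F)$ \emph{flares} if the functions
$$L^\sigma_g(x)=|\sigma(x)^{-1}(g)|\qquad(g\in F)$$
form a flaring family.

Notice that a flaring family still flares if its members are changed by
uniformly bounded factors, or if their finite sums are added to it. It
also still flares if its members are composed with a quasi-isometric
embedding $j\colon Q'\to Q$ of hyperbolic groups, where $j$ need not be a
homomorphism. This is clear for (F1). For (F2), let $y$ lie on a geodesic
from $x$ to $z$ in $Q'$. By the stability of quasigeodesics, $j(y)$ has
bounded distance from some point $y'$ on a geodesic from $j(x)$ to
$j(z)$. Then $L(j(y))$ is bounded by a fixed multiple of $L(y')$, while
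$d(j(x),y')$ and $d(y',j(z))$ are bounded below by increasing affine
functions of $d(x,y)$ and $d(y,z)$.

The length of reduced loops at $\ast$ in $\Gamma_1$ agrees up to a
bounded factor with the word length in $F_n$. Hence Proposition
\ref{flare}, together with the inclusion $K\to P$, shows that
\emph{$\rho$ flares}. The first assertion of Theorem \ref{main} is thus
a consequence of the following criterion. It is a variant of
\cite[Section 8]{DT}, and it rests on the combination theorem of Mj and
Sardar.

\begin{proposition}[Hyperbolicity Criterion]\label{crit}
If $\sigma\colon Q\to\Aut(F)$ flares, then $G=F\rtimes_\sigma Q$ is
hyperbolic.
\end{proposition}

\begin{proof}
Generate $G$ by the basis of $F$ and the generators of $Q$. Its Cayley
graph is then a metric graph bundle over the Cayley graph of $Q$, in the
sense of \cite{MS}. The base is hyperbolic. The fibres are regular trees
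of valence at least $4$, so that every vertex is the barycentre of an
ideal triangle. In this situation \cite[Theorem 4.3]{MS} states that $G$
is hyperbolic, provided that for every $\kappa\geq1$ there are $m$, $D$
and $\nu>1$ with the following property. Let $x_{-m},\dots,x_m$ be a
geodesic in $Q$, let $(y_i)$ and $(y'_i)$ be two
$\kappa$--quasi-isometric lifts of it to $G$, and let
$d_i=|y_i^{-1}y'_i|$ be their distance in the fibre over $x_i$. Then
$d_0\geq D$ implies $\max(d_{-m},d_m)\geq\nu d_0$.

To verify this, choose $m$ with $C\mu^{-m}\leq\frac18$. Write
$y_0=fx_0$ and $y'_0=f'x_0$ with $f,f'\in F$, and put $g=f^{-1}f'$. The
distance in the fibre between $fx_i$ and $f'x_i$ is $L^\sigma_g(x_i)$.
The element
$$(fx_i)^{-1}y_i=(x_i^{-1}x_0)(y_0^{-1}y_i)$$
of $F$ has length in $G$ bounded in terms of $\kappa$ and $m$. It thus
belongs to a fixed finite set, and its length in $F$ is at most some
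$D=D(\kappa,m)$. The same holds for $(f'x_i)^{-1}y'_i$. Now (F2) gives
$$d_0=L^\sigma_g(x_0)\leq\tfrac18\bigl(L^\sigma_g(x_{-m})+L^\sigma_g(x_m)\bigr)
\leq\tfrac14\bigl(\max(d_{-m},d_m)+2D\bigr).$$
For $d_0\geq D$ it follows that $\max(d_{-m},d_m)\geq2d_0$.
\end{proof}

\section{End of the proofs and some questions}\label{end}

Let $Q$ be as in Theorem \ref{main}. It is hyperbolic, and it has a
subgroup $Q'$ of finite index which we can identify with a quasiconvex
subgroup of $K$. By the observations in Section \ref{hyp}, the
restriction $\sigma$ of $\rho$ to $Q'$ flares.

We induce this action up to $Q$. For each coset $c\in Q/Q'$ choose a
representative $t_c$ and a copy $\{g_c\mid g\in F_n\}$ of $F_n$. Let
$F_N$ be the free product of these copies, with the union of their bases
as basis. Then
$$\hat\sigma(x)(g_c)=\bigl(\sigma(t_{xc}^{-1}\,x\,t_c)(g)\bigr)_{xc}$$
defines a homomorphism $\hat\sigma\colon Q\to\Aut(F_N)$. One has
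$L^{\hat\sigma}_{g_c}=L^\sigma_g\circ j_c$, where
$$j_c\colon Q\to Q',\qquad j_c(x)=t_c^{-1}\,x\,t_{x^{-1}c}$$
is one of finitely many quasi-isometries. Hence the functions
$L^{\hat\sigma}_{g_c}$ form a flaring family. As $Q$ permutes the
factors, the function $L^{\hat\sigma}_w$ of an arbitrary $w\in F_N$ is
the sum of the functions of the syllables of $w$. Thus $\hat\sigma$
flares, and $F_N\rtimes Q$ is hyperbolic by Proposition \ref{crit}.

Finally, any two closed surfaces of negative Euler characteristic have
homeomorphic finite covers, and $K\backslash X$ is such a surface if all
$A_s$ have order $2$. This completes the proof of Theorem \ref{main}.

\medskip
For Theorem \ref{second} we need a choice of the $A_s$ for which $K$
virtually fibres.

\begin{lemma}\label{fibre}
If $A_0,\dots,A_4$ have orders $3,3,3,6,6$, then $K$ has a subgroup of
finite index of the form $F_m\rtimes\Z$, with $2\leq m<\infty$.
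\end{lemma}

\begin{proof}
Counting the cells of $X$ gives the rational Euler characteristic
\begin{equation}\label{chi}
\chi(P)=1-\sum_s\frac1{|A_s|}+\sum_s\frac1{|A_s|\,|A_{s+2}|}
=1-\frac43+\frac13=0.
\end{equation}

Next we show that $X$ carries no non-zero square summable $2$--cycle.
This is a special case of the computations in \cite{Dy,DDJO}, and we
recall the argument. If all faces are oriented by means of the projection
to the pentagon $P\backslash X$, such a cycle is a function
$f\in\ell^2(P)$ whose sum over every coset $\gamma A_s$ vanishes. Let $W$
be the reflection group of the pentagon. For $w\in W$ with reduced
expression $s_1\dots s_r$ put
$$P_w=(A_{s_1}\smallsetminus\{1\})\cdots(A_{s_r}\smallsetminus\{1\}).$$
By the normal form theorem for graph products \cite{Gr}, these sets
partition $P$, and $|P_w|^{-1}=\tau_{s_1}\cdots\tau_{s_r}$ with
$\tau_s=(|A_s|-1)^{-1}$. Induction on $r$ shows that the sum of $f$ over
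$P_w$ is $(-1)^rf(1)$. Hence the Cauchy--Schwarz inequality gives
$$\|f\|^2\geq|f(1)|^2\sum_{w\in W}|P_w|^{-1}=|f(1)|^2\,W(\tau),$$
where $W(\tau)$ is the multivariable growth series of $W$. As a formal
power series it satisfies (see \cite[Chapter 17]{Da})
$$W(\tau)\Bigl(1-\sum_s\frac{\tau_s}{1+\tau_s}
+\sum_s\frac{\tau_s\,\tau_{s+2}}{(1+\tau_s)(1+\tau_{s+2})}\Bigr)=1.$$
If the series converged at our values of the $\tau_s$, then we could
clear denominators and evaluate this identity there. But the second
factor then takes the value $\chi(P)=0$. So the series diverges, and
$f(1)=0$. By translation we obtain $f=0$.

Thus the second $L^2$--Betti number of $K$ vanishes. As $K$ is infinite
and $\chi(K)=0$ by \eqref{chi}, all of its $L^2$--Betti numbers vanish.

Cutting each pentagon into five squares turns $X$ into a CAT$(0)$ square
complex. By Agol \cite{Ag2,Ag1}, a hyperbolic group which acts properly
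and cocompactly on a CAT$(0)$ cube complex is virtually special and hence
virtually RFRS. By Fisher \cite{Fi}, who extends a theorem of Kielak
\cite{Ki}, a virtually RFRS group of type $\mathrm{FP}_2(\QQ)$ whose
$L^2$--Betti numbers vanish up to degree $2$ has a subgroup of finite
index which maps onto $\Z$ with kernel of type $\mathrm{FP}_2(\QQ)$. Let
$R\rtimes\Z$ be such a subgroup of $K$.

Since $\cd_\QQ R\leq2$, the group $R$ is of type $\mathrm{FP}(\QQ)$.
Fel'dman's formula for the dimension of an extension with such a kernel
(see \cite[Theorem 5.5]{Bi}) gives
$\cd_\QQ R+1=\cd_\QQ(R\rtimes\Z)\leq2$. A torsion-free group of rational
cohomological dimension at most $1$ is free, by Dunwoody \cite{Du}. Hence
$R$ is free of finite rank $m$, and $m\geq2$ since $K$ is non-elementary
hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Take $K$ and $F_m\rtimes\Z$ as in Lemma \ref{fibre}. The group
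$$G=F_n\rtimes(F_m\rtimes\Z)=H\rtimes\Z,\qquad H=F_n\rtimes F_m\,,$$
has finite index in $F_n\rtimes K$ and is thus hyperbolic. In particular
$H$ contains no Baumslag--Solitar group. It is the fundamental group of a
finite aspherical $2$--complex, namely the union of $m$ mapping tori
along a rose.

We claim that $H$ does not split over a virtually cyclic (possibly
finite) subgroup. Otherwise it acts minimally on a tree $T$, not a point,
with virtually cyclic edge stabilizers. If the normal subgroup $F_n$
fixed a point, it would fix all of $T$, which is impossible. So $F_n$ has
a unique minimal subtree, on which it acts cocompactly since it is
finitely generated. This subtree is $H$--invariant and hence equal to
$T$. It follows that the image of an edge stabilizer has finite index in
$H/F_n=F_m$, which contradicts $m\geq2$.

By the theorems of Paulin and Rips (see \cite{Pa,BF2}), a hyperbolic
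group without such a splitting has finite outer automorphism group. If
$H$ were hyperbolic, some element of $G$ with non-trivial image in $\Z$
would therefore centralize $H$. Then $G$ would contain $\Z^2$, a
contradiction.
\end{proof}

\begin{remark}
In this example no non-trivial element of $F_m$ has a non-trivial
periodic conjugacy class in $F_n$, as this would give a subgroup $\Z^2$
of $G$. Thus the criterion of \cite{BF1,Bri} for cyclic quotients does
not extend to free quotients of higher rank.
\end{remark}

We close with two limitations of the construction. The first one concerns
irreducibility. By \eqref{a}, the infinite group
$K\cap\langle A_t\mid t\neq s\rangle$ preserves the proper free factor of
$F_n$ which is carried by the edges of colour different from $s$. Hence
$\rho(K)$ contains reducible elements of infinite order, and it is not
convex cocompact in the sense of \cite{DT}. For a surface kernel a
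reducible element always produces a subgroup $\Z^2$, while for a free
kernel it need not, and this is what leaves room for the commutation
relations of Section \ref{aut}. Our examples do not decide whether
$\Out(F_n)$ has a purely atoroidal convex cocompact surface subgroup.

The second one concerns dimension. Sections \ref{aut} and \ref{turns}
work equally well for more than five colours, but observation (ii) in
Section \ref{growth} does not, and all quotients obtained here have
virtual cohomological dimension at most $2$. We do not know whether the
fundamental group of a closed hyperbolic $3$--manifold can be the
quotient of a hyperbolic group by a non-abelian free group of finite
rank.

\begin{thebibliography}{99}

\bibitem{Ag1} I Agol, \emph{Criteria for virtual fibering}, J. Topol. 1
(2008) 269--284

\bibitem{Ag2} I Agol, \emph{The virtual Haken conjecture}, with an
appendix by I Agol, D Groves and J Manning, Doc. Math. 18 (2013)
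1045--1087

\bibitem{BF1} M Bestvina, M Feighn, \emph{A combination theorem for
negatively curved groups}, J. Differential Geom. 35 (1992) 85--101

\bibitem{BF2} M Bestvina, M Feighn, \emph{Stable actions of groups on
real trees}, Invent. Math. 121 (1995) 287--321

\bibitem{BFH} M Bestvina, M Feighn, M Handel, \emph{Laminations, trees,
and irreducible automorphisms of free groups}, Geom. Funct. Anal. 7
(1997) 215--244

\bibitem{BHLM} I Bhattacharyya, R Halder, N Lazarovich, M Mj,
\emph{Finiteness of Cannon--Thurston fibers}, arXiv:2603.22428

\bibitem{Bi} R Bieri, \emph{Homological dimension of discrete groups},
2nd edition, Queen Mary College Mathematics Notes (1981)

\bibitem{Bo} M Bourdon, \emph{Immeubles hyperboliques, dimension conforme
et rigidit\'e de Mostow}, Geom. Funct. Anal. 7 (1997) 245--268

\bibitem{Bra} N Brady, \emph{Branched coverings of cubical complexes and
subgroups of hyperbolic groups}, J. London Math. Soc. 60 (1999) 461--480

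\bibitem{BH} M\,R Bridson, A Haefliger, \emph{Metric spaces of
non-positive curvature}, Springer (1999)

\bibitem{Bri} P Brinkmann, \emph{Hyperbolic automorphisms of free
groups}, Geom. Funct. Anal. 10 (2000) 1071--1089

\bibitem{CV} M Culler, K Vogtmann, \emph{Moduli of graphs and
automorphisms of free groups}, Invent. Math. 84 (1986) 91--119

\bibitem{DGK} J Danciger, F Gu\'eritaud, F Kassel, \emph{Convex
cocompactness in pseudo-Riemannian hyperbolic spaces}, Geom. Dedicata 192
(2018) 87--126

\bibitem{Da} M\,W Davis, \emph{The geometry and topology of Coxeter
groups}, Princeton Univ. Press (2008)

\bibitem{DDJO} M\,W Davis, J Dymara, T Januszkiewicz, B Okun,
\emph{Weighted $L^2$--cohomology of Coxeter groups}, Geom. Topol. 11
(2007) 47--138

\bibitem{DT} S Dowdall, S\,J Taylor, \emph{Hyperbolic extensions of free
groups}, Geom. Topol. 22 (2018) 517--570

\bibitem{Du} M\,J Dunwoody, \emph{Accessibility and groups of
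cohomological dimension one}, Proc. London Math. Soc. 38 (1979) 193--215

\bibitem{Dy} J Dymara, \emph{Thin buildings}, Geom. Topol. 10 (2006)
667--694

\bibitem{FM} B Farb, L Mosher, \emph{Convex cocompact subgroups of
mapping class groups}, Geom. Topol. 6 (2002) 91--152

\bibitem{Fi} S\,P Fisher, \emph{Improved algebraic fibrings}, Compos.
Math. 160 (2024) 2203--2227

\bibitem{Ge} S\,M Gersten, \emph{Subgroups of word hyperbolic groups in
dimension 2}, J. London Math. Soc. 54 (1996) 261--283

\bibitem{Gr} E\,R Green, \emph{Graph products of groups}, PhD thesis,
University of Leeds (1990)

\bibitem{IMM} G Italiano, B Martelli, M Migliorini, \emph{Hyperbolic
5--manifolds that fiber over $S^1$}, Invent. Math. 231 (2023) 1--38

\bibitem{JL} A J\"ager, M Lustig, \emph{Free group automorphisms with
many fixed points at infinity}, Geom. Topol. Monogr. 14 (2008) 321--333

\bibitem{KL} I Kapovich, M Lustig, \emph{Ping-pong and Outer space}, J.
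Topol. Anal. 2 (2010) 173--201

\bibitem{KeL} A\,E Kent, C\,J Leininger, \emph{Atoroidal surface
bundles}, arXiv:2405.12067

\bibitem{Ki} D Kielak, \emph{Residually finite rationally solvable groups
and virtual fibring}, J. Amer. Math. Soc. 33 (2020) 451--486

\bibitem{MS} M Mj, P Sardar, \emph{A combination theorem for metric
bundles}, Geom. Funct. Anal. 22 (2012) 1636--1707

\bibitem{Mo} L Mosher, \emph{Hyperbolic extensions of groups}, J. Pure
Appl. Algebra 110 (1996) 305--314

\bibitem{Pa} F Paulin, \emph{Outer automorphisms of hyperbolic groups and
small actions on $\mathbb R$--trees}, from: ``Arboreal group theory'',
MSRI Publ. 19, Springer (1991) 331--343

\bibitem{Ri} E Rips, \emph{Subgroups of small cancellation groups}, Bull.
London Math. Soc. 14 (1982) 45--47

\bibitem{Uy} C Uyanik, \emph{Hyperbolic extensions of free groups from
atoroidal ping-pong}, Algebr. Geom. Topol. 19 (2019) 1385--1411

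\bibitem{Vi} \`E\,B Vinberg, \emph{Discrete linear groups generated by
reflections}, Math. USSR Izv. 5 (1971) 1083--1119

\end{thebibliography}

\end{document}
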